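# Expansions of the real field by closed sets are noiseless or define the integers

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the main conjecture of Miller's tameness program: if an expansion of the real field by closed sets does not define $\mathbb Z$, then every definable set has interior or is nowhere dense. We also prove the more general form of the conjecture, for expansions of $(\mathbb R,<,+)$, and its analogue for definably complete fields. Over $\mathbb R$, we show that every definable set is a finite union of unions of path components of locally closed definable sets, and that every definable group is a Lie group.

## 1. Introduction

"Definable" means definable with parameters. Let $\mathcal M=(M,<,+,\dots)$ expand a densely ordered abelian group. Its *open core* $\mathcal M^\circ$ is the structure generated by the closed definable subsets of all $M^n$. So $\mathcal M=\mathcal M^\circ$ when $\mathcal M$ is an expansion by closed sets and continuous functions. A structure is *noiseless* if every definable subset of every $M^n$ has interior or is nowhere dense. An expansion of $(\mathbb R,<,+)$ is *type A* if no somewhere dense definable subset of $\mathbb R$ has a definable ordering of type $\omega$. By Hieronymi's theorem [H], an expansion of the real field is type A exactly when it does not define $\mathbb Z$.

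Miller's program [M2] asks how much of o-minimal geometry survives under weaker hypotheses. Positive results, such as Fornasiero's theory of groups in d-minimal structures [F2], usually assume at least noiselessness. The main conjecture of the program says that this assumption is automatic (see [W, Conjecture 1] and [AG, §1]).

**Conjecture.** *If $\mathcal R$ is type A, then $\mathcal R^\circ$ is noiseless. In particular, this holds if $\mathcal R$ expands the real field and does not define $\mathbb Z$.*

### Previous results

The conjecture was known in the following cases.

* Expansions of the real field that define no infinite discrete subset of $\mathbb R$ (Miller–Speissegger [MS]; see also [DMS]).
* Expansions of o-minimal structures by closed zero-dimensional sets (based on Friedman–Miller [FM]; see [F1] and [W, §2]).
* NIP structures (Walsberg [W]) and, most recently, $\mathrm{NTP}_2$ structures (Andújar Guerrero [AG]).

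For general type A structures, the conclusion was known for projections of constructible definable sets (Fornasiero–Hieronymi–Walsberg [FHW]; see also [F1] and Hieronymi–Miller [HM]). That covers one block of quantifiers. The general case cannot be reduced to it by eliminating quantifiers: there is a Cantor set $K$ such that $(\mathbb R,+,\cdot,K)$ is type A and defines sets at every level of the projective hierarchy [FKMS].

### New results

The structure $\mathcal M$ is *definably complete* if every nonempty bounded definable subset of $M$ has a supremum. Call a family $(X_{r,s})_{r,s>0}$ *increasing* if $X_{r,s}\subseteq X_{r',s'}$ whenever $r\le r'$ and $s\ge s'$. The family may depend on only one of the two indices. Consider the following strong Baire property.

**(SB)** *The union of a definable increasing family of nowhere dense subsets of $M$ is nowhere dense.*

**Theorem A.** *Let $\mathcal M$ be a definably complete expansion of a densely ordered abelian group. If $\mathcal M$ satisfies (SB), then $\mathcal M^\circ$ is noiseless. In particular, the following structures have noiseless open core:*

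1. *every type A expansion of $(\mathbb R,<,+)$;*
2. *every expansion of the real field that does not define $\mathbb Z$;*
3. *every definably complete expansion of an ordered field that defines no discrete subring containing $1$.*

Over $\mathbb R$ we can describe the definable sets. Given $\mathcal R$, let $\mathcal R^\sharp$ be the collection of all sets $X_1\cup\dots\cup X_m$, where each $X_i$ is an arbitrary union of path components of a locally closed $\mathcal R$-definable set.

For nonempty $X\subseteq\mathbb R^n$, let $\dim X$ be the largest $d$ such that some coordinate projection of $X$ to $\mathbb R^d$ is somewhere dense, and put $\dim\emptyset=-\infty$. In a noiseless structure this is the usual dimension of a definable set.

**Theorem B.** *Let $\mathcal R$ be a type A expansion of $(\mathbb R,<,+)$.*

1. *$\mathcal R^\sharp$ is closed under Boolean operations, products and coordinate projections. It is therefore the collection of definable sets of an expansion of $\mathcal R^\circ$.*
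2. *$\mathcal R^\sharp$ is noiseless, and it contains every union of path components of each of its members.*
3. *The topological dimension of every nonempty $X\in\mathcal R^\sharp$ equals $\dim X$.*

The next theorem extends results of Pillay [P] and Otero–Peterzil–Pillay [OPP] (o-minimal structures) and of Fornasiero [F2] (d-minimal structures), in the case of structures on $\mathbb R$. It applies in particular to every expansion of the real field by closed sets that does not define $\mathbb Z$.

**Theorem C.** *Let $\mathcal R$ be type A, and let "definable" refer to $\mathcal R^\sharp$.*

1. *A definable group $G$ of dimension $d$ has a unique group topology in which some definable map from an open box in $\mathbb R^d$ to $G$ is an open embedding. This topology makes $G$ a Lie group, possibly with uncountably many components. The identity component is definable, and definable homomorphisms are continuous.*
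2. *A definable associative ring of positive dimension without zero divisors is isomorphic to $\mathbb R$, $\mathbb C$ or the quaternions.*

Further consequences appear in Section 7.

### The method

The key step is Lemma 3.1. Let $E\subseteq M^d\times M$ be closed, definable and nowhere dense. Over a suitable box in $M^d$, there are arbitrarily small numbers that occur as a distance in *no* fibre of $E$. These numbers stop points of the fibres from colliding as the parameter moves, even when the fibres are Cantor sets. It follows that a definable set, however complicated it is within a fibre, is constant in the direction of the parameter. We show that this property survives quantification.

Sections 4 and 5 give two separate deductions of the conjecture from Lemma 3.1.

## 2. Consequences of (SB)

In Sections 2–4, $\mathcal M$ is a definably complete expansion of a densely ordered abelian group, and except in §4.2 it satisfies (SB). The group is divisible [M1]. Fix a positive element $1$, and let $|\cdot|$ be the maximum norm.

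A *box* is a product of nonempty bounded open intervals, and $M^0$ is a point. *Compact* means definable, closed and bounded. We use the following facts from [M1].

* Continuous definable images of compact sets are compact. Hence projection along a compact factor preserves closedness of definable sets, and disjoint compact sets are at positive distance.
* A definable family $(K_s)_{s>0}$ of nonempty compact sets that shrinks as $s\to0$ has nonempty intersection.
* Intervals and boxes are definably connected.

A *gap* of a closed definable $C\subseteq M$ is a maximal open interval, possibly unbounded, in $M\setminus C$. For $A\subseteq M^d\times M^k$, write $A_x$ for the fibre over $x$, and put $A|_U=A\cap(U\times M^k)$. For open $U$, we say that $A$ is *open over* $U$ if the projection $A|_U\to U$ is an open map.

The results of this section are essentially known for type A structures and for fields [FHW, F1], by methods from [MS, DMS]. We prove them from (SB) alone.

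For a bounded definable lower semicontinuous function $f$ on an open set, put
$$J_s(f)=\{x:\limsup_{x'\to x}f(x')\ge f(x)+s\}.$$
This set is nowhere dense. Indeed, any box $V$ in the domain contains the nonempty open set $\{x\in V:f(x)>\sup_Vf-s\}$, which misses $J_s(f)$. The function $f$ is continuous outside $\bigcup_{s>0}J_s(f)$.

**Proposition 2.1.** *The following hold for all $d$ and $k$.*

(a) *The union of a definable increasing family of nowhere dense subsets of $M^d$ is nowhere dense.*

(b) *Let $V\subseteq M^d$ be a box, and let $F$ be a definable closed subset of $V\times M^k$ with all fibres over $V$ nonempty. Then $F$ has a continuous definable section over a sub-box of $V$.*

(c) *If $F\subseteq M^d\times M^k$ is closed, definable and nowhere dense, then $\{x:F_x\text{ has interior}\}$ is nowhere dense.*

(d) *Every closed definable $F\subseteq M^d\times M^k$ is open over some definable dense open $U\subseteq M^d$.*

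*Proof.* Statement (a) is trivial for $d=0$. We assume (a) for $d$, prove (b)–(d) for $d$, and then prove (a) for $d+1$. Note this consequence of (a):

(∗) If a definable increasing family of relatively closed subsets of a box in $M^d$ covers that box, then some member contains a box.

(b) By (∗), after shrinking $V$ and intersecting $F$ with some $V\times[-r,r]^k$, we may assume that $F$ is bounded. The function $f(x)=\min\{y_1:y\in F_x\}$ is lower semicontinuous. By (a) applied to the sets $J_s(f)$, it is continuous on a sub-box. Restrict to that box, intersect $F$ with $\{y_1=f(x)\}$, and repeat with the remaining coordinates.

(c) The set
$$A_{r,s}=\{(x,y):|y|\le r,\ y+[-s,s]^k\subseteq F_x\}$$
is closed, and so is its projection to $M^d$. If the projection contained a box, a continuous section given by (b) would show that $F$ has interior. So these projections are nowhere dense, and (a) applies to their union.

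(d) Put $\rho(x,y)=\min(1,\operatorname{dist}(y,F_x))$, with value $1$ if $F_x=\emptyset$. This function is lower semicontinuous, and it is $1$-Lipschitz in $y$. By (c), the sets
$$B_s=\{x:(\operatorname{cl}J_s(\rho))_x\text{ has interior}\}$$
are nowhere dense. By (a), the complement $U$ of the closure of their union is dense.

If $(x,y)\in J_{3s}(\rho)$, then $(x,y')\in J_s(\rho)$ whenever $|y'-y|\le s$, so $x\in B_s$. Thus $\rho$ is continuous on $U\times M^k$. This implies that $F$ is open over $U$.

(a) for $d+1$. Let $X=\bigcup X_{r,s}\subseteq M^{d+1}$. We may assume that each $X_{r,s}$ is closed. Let $\widetilde X$ be the closure of $\{(x,y,r,s):(x,y)\in X_{r,s}\}$. If $(x,y,r,s)\in\widetilde X$ and $r,s>0$, then $(x,y)\in X_{2r,s/2}$. So $X$ is the projection of $\widetilde X\cap\{r,s>0\}$. By (d) for $\widetilde X$, the set $X$ is open over a definable dense open $U\subseteq M^d$. By (c), (a) and (SB), we may shrink $U$ so that $X_x$ is nowhere dense for every $x\in U$.

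Let $V\times I$ be a box with $V\subseteq U$. The sets
$$G_s=\{(x,y)\in V\times M:(y-s,y+s)\subseteq I\setminus X_x\}$$
are bounded and closed in $V\times M$, and their projections cover $V$. By (∗) and (b), some $G_s$ has a continuous section $g$ over a box $V'$. Then $\{(x,y):x\in V',\ |y-g(x)|<s\}$ is a nonempty open subset of $V\times I$ that misses $X$. ∎

For $E,E'\subseteq M^d\times M$, put
$$E+E'=\{(x,y+y'):y\in E_x,\ y'\in E'_x\}.$$
Define $-E$, $E-E'$, $\frac12E$ and $E\pm1$ fibrewise in the same way.

**Lemma 2.2.** *If $E$ and $E'$ are definable and nowhere dense, so is $E+E'$.*

*Proof.* By taking closures, truncating, and using 2.1(a), we may assume that $E$ and $E'$ are compact. Then $E+E'$ is compact. By 2.1(c), it suffices to show that $C+C'$ is nowhere dense whenever $C,C'\subseteq M$ are compact and nowhere dense.

Let $C_s$ be the set of endpoints in $M$ of the gaps of $C$ of length at least $s$, including the unbounded gaps. Define $C'_s$ likewise. Each of these sets is a union of two bounded $s$-separated sets, so it is compact and discrete. Hence every definable subset of $C_s\times C'_s$ is compact, and therefore so is every definable subset of $C_s+C'_s$. In particular $C_s+C'_s$ is closed and contains no interval.

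By (SB), $\bigcup_s(C_s+C'_s)$ is nowhere dense. This union is dense in $C+C'$. ∎

## 3. Barriers

Let $E\subseteq M^d\times M$ be closed, definable and nowhere dense, and let $V\subseteq M^d$ be a box. A *barrier* for $E$ over $V$ is an element $\delta>0$ such that
$$\delta\ne|y|\quad\text{and}\quad\delta\ne|y-y'|\qquad\text{for all }x\in V\text{ and }y,y'\in E_x.$$
Call $V$ *regular for $E$* if:

* $E$ is open over $V$, and $E_x$ is nowhere dense for all $x\in V$;
* there are arbitrarily small and arbitrarily large barriers for $E$ over $V$.

Regularity is a first-order condition on the endpoints of $V$, and it passes to sub-boxes.

**Lemma 3.1.** *Every box in $M^d$ contains a box that is regular for $E$.*

*Proof.* Let $L$ be the closure of $E\cup(-E)\cup(E-E)$. It is nowhere dense by Lemma 2.2. Write $L^\delta=\{x:(x,\delta)\in L\}$. Any $\delta>0$ with $L^\delta\cap V=\emptyset$ is a barrier over $V$.

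By Proposition 2.1, we may shrink the given box $V$ so that $E$ and $L$ are open over $V$ and have nowhere dense fibres there. We first obtain arbitrarily small barriers.

*Case 1: for every $x\in V$, the fibre $L_x$ misses some interval $(0,s)$.* The sets $\{x\in V:L_x\cap(0,s)=\emptyset\}$ cover $V$. They are relatively closed, because $L$ is open over $V$. By (∗), one of them contains a box. Over that box, every $\delta\in(0,s)$ is a barrier.

*Case 2: for some $x_0\in V$, the fibre $L_{x_0}$ has arbitrarily small positive elements.* Put
$$C=L_{x_0}\cup\operatorname{cl}\{\delta:L^\delta\text{ has interior}\}.$$
This set is closed. It is nowhere dense by 2.1(c), applied with the last coordinate as base.

Let $D_{r,s}$ be the set of points of $[-r,r]$ that are midpoints of bounded gaps of $C$ of length at least $s$. It is compact and discrete. Since $C$ is nowhere dense and has arbitrarily small positive elements, $D=\bigcup D_{r,s}$ also has arbitrarily small positive elements.

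The set $B_{r,s}=\bigcup_{\delta\in D_{r,s}}L^\delta$ is closed. Suppose that it contains a box. By 2.1(b), there is a continuous map $g$ from a box to $D_{r,s}$ whose graph lies in $L$. This map is locally constant. So $L^\delta$ has interior for some $\delta\in D$, which contradicts $D\cap C=\emptyset$.

Thus each $B_{r,s}$ is nowhere dense. By 2.1(a), some sub-box of $V$ misses all of them. Over that box, every positive element of $D$ is a barrier.

Now shrink again to obtain arbitrarily large barriers. If every $L_x$ is bounded above, argue as in Case 1 with $(r,\infty)$ in place of $(0,s)$. Otherwise argue as in Case 2 with a fibre $L_{x_0}$ that is unbounded above; then $D$ is unbounded above as well. ∎

## 4. Proof of Theorem A

### 4.1. The induction

Let $X,T\subseteq M^n$ be definable. Say that $X$ is *split in $T$* if there is a definable family $(P_b)$ of relatively clopen subsets of $T$ with the following property: for all $p\in T\cap X$ and $q\in T\setminus X$, some $P_b$ contains exactly one of $p$ and $q$.

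If $X$ is split in $T$, then it is split in every definable subset of $T$. If moreover $T$ is definably connected, then $T\subseteq X$ or $T\cap X=\emptyset$.

For $E\subseteq M^d\times M$, put
$$E^{[k]}=\{(x,z)\in M^d\times M^k:z\in(E_x)^k\},\qquad E^{[0]}=M^d.$$

**Definition.** A definable $X\subseteq M^n$ is *good* if the following holds for every division of the $n$ coordinates into $d$ base coordinates and $k=n-d$ fibre coordinates, and every closed definable nowhere dense $E\subseteq M^{d+1}$: each box in $M^d$ contains a box $V$ such that $X$ is split in $E^{[k]}|_V$.

Taking $k=0$ shows that a good set has nowhere dense boundary. So a good set has interior or is nowhere dense.

Good sets are closed under Boolean operations. Complements are immediate. For unions, shrink the box twice and combine the two families.

**Lemma 4.1.** *Closed definable sets are good.*

*Proof.* Let $F$ be closed and definable. Fix a division of the coordinates, a set $E$ and a box. We may replace $F$ by $F\cap E^{[k]}$. Choose a sub-box $V$ that is regular for $E$ and over which $F$ is open. For each barrier $\delta$, put
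$$P_\delta=\{(x,z)\in E^{[k]}|_V:\ |z-z'|<\delta\text{ for some }z'\in F_x\}.$$
This set is relatively open, because $F$ is open over $V$.

No two points of $(E_x)^k$ are at distance exactly $\delta$. So we may replace $<$ by $\le$ in the definition, and $P_\delta$ is also relatively closed.

Since there are arbitrarily small barriers, $\bigcap_\delta P_\delta=F|_V$. Hence the definable family $(P_\delta)$ splits $F$. ∎

**Lemma 4.2.** *If $X\subseteq M^{n+1}$ is good, so is its projection $Y$ to the first $n$ coordinates.*

*Proof.* Fix a division $(x,z)\in M^d\times M^k$ of the first $n$ coordinates, and write $y$ for the last coordinate. Fix a closed definable nowhere dense $E\subseteq M^{d+1}$ and a box $V_0\subseteq M^d$.

*Step 1: restricting the quantifier to a nowhere dense set.* Put
$$B_0=\{(x,y):y\in\operatorname{bd}(X_{x,z})\text{ for some }z\in(E_x)^k\}.$$
Apply the goodness of $X$ with base coordinates $(x,y)$ and the closed nowhere dense set $\{(x,y,w):(x,w)\in E\}$. We find that every box in $M^{d+1}$ contains a box $V\times I$ such that $X$ is split in
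$$\{(x,z,y):x\in V,\ z\in(E_x)^k,\ y\in I\}.$$
Each segment $\{(x,z)\}\times I$ in this set is definably connected, so it lies in $X$ or misses $X$. Hence $B_0$ misses $V\times I$. This shows that $B_0$ is nowhere dense.

Let $B=\operatorname{cl}(B_0)\cup(M^d\times\{0\})$, and let $E'$ be the closure of
$$E\cup\tfrac12(B+B)\cup(B+1)\cup(B-1).$$
By Lemma 2.2, $E'$ is nowhere dense. For every $x$, the fibre $E'_x$ contains $B_x$ and meets every gap of $B_x$. For $z\in(E_x)^k$, each gap of $B_x$ lies in $X_{x,z}$ or misses it. Therefore, for all $(x,z)\in E^{[k]}$,
$$(x,z)\in Y\iff(x,z,y)\in X\text{ for some }y\in E'_x.\tag{1}$$

*Step 2: projecting clopen sets.* Choose a box $V\subseteq V_0$ that is regular for $E'$ and such that $X$ is split in $(E')^{[k+1]}|_V$. Let $K\subseteq V$ be the closure of a smaller box. Put
$$T=E^{[k]}|_K,\qquad T'=\{(x,z,y):(x,z)\in T,\ y\in E'_x\}.$$
It suffices to show that $Y$ is split in $T$.

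Since $E\subseteq E'$, the set $X$ is split in $T'$, say by the family $(P_b)$. The projection $\pi:T'\to T$ is open, because $E'$ is open over $V$. By (1), $Y\cap T=\pi(X\cap T')$.

For each barrier $r$ for $E'$ over $V$, the set
$$T'_r=\{(x,z,y)\in T':|(z,y)|<r\}$$
is compact and open in $T'$. These sets cover $T'$.

Call an index $b$ *$(r,s)$-uniform* if $P_b$ separates no two points of $T'_r$ at distance less than $s$. For fixed $r$, every $b$ is $(r,s)$-uniform for all small $s$, since $T'_r\cap P_b$ and $T'_r\setminus P_b$ are disjoint compact sets. For $p\in T'_r$, put
$$Q(p,r,s)=\{q\in T'_r:\ (q\in P_b\Leftrightarrow p\in P_b)\text{ for every $(r,s)$-uniform }b\}.$$
Two points of $T'_r$ at distance less than $s$ are both inside or both outside this set. So $Q(p,r,s)$ is compact and open in $T'$. Consequently the sets $\pi Q(p,r,s)$ form a definable family of clopen subsets of $T$.

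We claim that this family splits $Y$. Let $u\in Y\cap T$, and suppose that no member of the family separates $u$ from a point $v\in T$. Choose $p\in X\cap T'$ over $u$, and a barrier $r$ with $p\in T'_r$. Then $v\in\pi Q(p,r,s)$ for all $s>0$.

The nonempty compact sets $Q(p,r,s)\cap\pi^{-1}(v)$ shrink as $s\to0$, so they have a common point $q$. No $P_b$ separates $q$ from $p$. Hence $q\in X$, and $v\in Y$. ∎

Give $\mathcal M^\circ$ the language with one predicate for each closed definable set. We claim that every formula, in any list of variables containing its free variables, defines a good set. Atomic formulas define closed sets, so Lemma 4.1 applies to them. The claim follows by induction, using closure under Boolean operations and Lemma 4.2. Thus $\mathcal M^\circ$ is noiseless.

### 4.2. The three special cases

Type A structures satisfy (SB) by [HW, Lemma 3.4], as stated in [FHW, §3]. This gives (1). Statement (2) is a special case of (3).

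For (3) we use [FH, Theorem A]: if a definably complete expansion of an ordered field defines no discrete subring, then the image of every discrete definable subset of $M^n$ under a definable map to $M$ is nowhere dense. That this implies (SB) is observed in [F1]. Here is a proof.

By taking closures, truncating and putting $(r,s)=(t,1/t)$, it suffices to treat $X=\bigcup_{t>0}X_t$, where the $X_t$ are compact, nowhere dense and increasing with $t$. We may assume that $X$ has at least two points.

Suppose first that there is an unbounded discrete definable $D\subseteq M_{>0}$. The set of triples $(t,a,b)$ such that $t\in D$ and $(a,b)$ is a bounded gap of $X_t$ is discrete. Its projections to the second and third coordinates are therefore nowhere dense, and their union is dense in $X$.

Otherwise every discrete definable subset of $M$ is bounded. It is then also closed, as the maps $x\mapsto1/(x-a)$ show. Each $X_t$ is discrete, because a non-isolated point would be a limit of the discrete set of midpoints of its bounded gaps. So the graph of the function $x\mapsto\inf\{t:x\in X_t\}$ on $X$ is discrete. Its projection $X$ is nowhere dense.

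This completes the proof of Theorem A. ∎

## 5. Local triviality and the proof of Theorem B

From now on $\mathcal R$ is a type A expansion of $(\mathbb R,<,+)$. The homeomorphisms constructed in this section are not claimed to be definable in $\mathcal R$.

**Lemma 5.1.** *Let $V$ be regular for $E$. There are a closed nowhere dense $C\subseteq\mathbb R$ and increasing homeomorphisms $h_x$ of $\mathbb R$, for $x\in V$, such that $h_x(C)=E_x$ and $(x,y)\mapsto(x,h_x(y))$ is a homeomorphism of $V\times\mathbb R$.*

*Proof.* Let $I$ be a compact interval whose endpoints are barriers or negatives of barriers. The set $\{x\in V:E_x\cap I\ne\emptyset\}$ is clopen in $V$, so it is empty or all of $V$. In the second case $x\mapsto E_x\cap I$ is continuous in the Hausdorff metric, since $E$ is closed and is open over $V$. In particular, if one fibre over $V$ is empty then all are, and the lemma is trivial. Assume that the fibres are nonempty.

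A *band* is a set $\{(x,y):x\in V,\ a(x)<y<b(x)\}$ such that $(a(x),b(x))$ is a gap of $E_x$ for every $x\in V$. Here each of $a,b$ is either continuous and real-valued or identically infinite. We claim that every gap of every fibre extends to a band.

For a gap $(a,\infty)$, choose a barrier $r>|a|$. By the first paragraph, no fibre meets $[r,\infty)$. So $a(x)=\max(E_x\cap[-r,r])$ works. Gaps $(-\infty,b)$ are handled symmetrically.

For a bounded gap $(a,b)$, choose barriers $r>\max(|a|,|b|)$ and $\delta<b-a$. Each set $E_x\cap[-r,r]$ has finitely many bounded gaps of length at least $\delta/2$, and none of length exactly $\delta$. By Hausdorff continuity, the number of its bounded gaps longer than $\delta$ is locally constant, hence constant. For the same reason, the endpoints of the $j$th such gap vary continuously. This proves the claim.

A band is connected and clopen in $(V\times\mathbb R)\setminus E$. So distinct bands are disjoint, and, as $V$ is connected, one of them lies above the other throughout $V$.

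Fix $x_0\in V$ and put $C=E_{x_0}$. The bands give an order-preserving bijection from the gaps of $C$ to the gaps of $E_x$. Map each bounded gap onto its partner by an increasing affine map, and each unbounded gap by a translation. The result is an increasing bijection between dense subsets of $\mathbb R$. It extends uniquely to an increasing homeomorphism $h_x$, and $h_x(C)=E_x$.

For $y$ in the dense set $\mathbb R\setminus C$, the map $x\mapsto h_x(y)$ is continuous. By monotonicity, $h_x(y)$ is jointly continuous in $(x,y)$. The resulting continuous bijection of $V\times\mathbb R$ is a homeomorphism by invariance of domain. ∎

**Lemma 5.2.** *Let $C\subseteq\mathbb R$ be closed and nowhere dense, and let $S$ be a connected space. If $A\subseteq S\times C^k$ is closed and the projection $A\to S$ is open, then all fibres of $A$ are equal.*

*Proof.* For each compact open $P\subseteq C^k$, the set $\{t\in S:A_t\cap P\ne\emptyset\}$ is clopen. Such sets $P$ form a basis of $C^k$, and the fibres are closed. ∎

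Call $Z\subseteq\mathbb R^d\times\mathbb R^k$ *thin over $\mathbb R^d$* if its image under each map $(x,z)\mapsto(x,z_j)$ is nowhere dense. This holds whenever $\dim Z\le d$. We apply $h_x$ to tuples coordinatewise.

**Lemma 5.3.** *Let $Z$ be closed, definable and thin over $\mathbb R^d$, and let $F_1,\dots,F_m\subseteq Z\times\mathbb R$ be closed and definable. There is a definable dense open $U\subseteq\mathbb R^d$ that is a union of boxes $V$ with the following property. There are $C$ and $(h_x)_{x\in V}$ as in Lemma 5.1 such that $Z_x\subseteq h_x(C)^k$ for $x\in V$, and*
$$F_i|_V=H(V\times A_i)\quad\text{for some }A_i\subseteq C^k\times\mathbb R,$$
*where $H(x,z,y)=(x,h_x(z),h_x(y))$.*

*Proof.* By thinness and 2.1(d), there is a closed definable nowhere dense $E\subseteq\mathbb R^{d+1}$ such that:

* $Z\subseteq E^{[k]}$;
* each $F_i$, viewed as a family with base coordinates $(x,y)$, is open over $\mathbb R^{d+1}\setminus E$.

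Let $U$ be the union of all boxes that are regular for $E$ and over which every $F_i\cap E^{[k+1]}$ is open. This set is definable and open. It is dense by Lemma 3.1 and 2.1(d).

For such a box $V$, take $C$ and $h_x$ from Lemma 5.1. The set $H^{-1}(F_i|_V)$ is closed in $V\times C^k\times\mathbb R$. Its part with $y\in C$ is independent of $x$, by Lemma 5.2 with $S=V$. For each gap $I$ of $C$, its part with $y\in I$ is independent of $(x,y)$, by Lemma 5.2 with $S=V\times I$. ∎

Let $\mathcal F$ be a finite family of closed definable subsets of $\mathbb R^n$. An *$\mathcal F$-path* is a path $[0,1]\to\mathbb R^n$ along which membership in each $F\in\mathcal F$ is constant.

**Proposition 5.4 (path lifting).** *For every finite family $\mathcal F$ of closed definable subsets of $\mathbb R^{n+1}$, there is a finite family $\mathcal Z$ of closed definable subsets of $\mathbb R^n$ such that every $\mathcal Z$-path $\gamma$ lifts to an $\mathcal F$-path starting at any prescribed point over $\gamma(0)$.*

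*Proof.* We construct closed definable sets
$$\mathbb R^n=Z_n\supseteq Z_{n-1}\supseteq\dots\supseteq Z_{-1}=\emptyset,\qquad\dim Z_d\le d.$$
Suppose that $Z_d$ is given. For each coordinate projection $\pi:\mathbb R^n\to\mathbb R^d$, apply Lemma 5.3 to $Z_d$ and the sets $F\cap(Z_d\times\mathbb R)$, $F\in\mathcal F$. This gives a dense open set $U_\pi$. Put
$$Z_{d-1}=Z_d\setminus\bigcup_\pi\pi^{-1}(U_\pi).$$
Each $\pi(Z_{d-1})$ misses $U_\pi$, so $\dim Z_{d-1}<d$.

Let $\mathcal Z=\{Z_0,\dots,Z_n\}$. A $\mathcal Z$-path $\gamma$ lies in some $Z_d\setminus Z_{d-1}$. After subdividing $[0,1]$ into finitely many intervals, we may assume that it lies over a single box $V$ from Lemma 5.3, for a single $\pi$.

Then $\gamma(t)=(x(t),h_{x(t)}(c(t)))$ for a path $c$ in $C^k$. Since $C^k$ is totally disconnected, $c$ is constant. The paths $t\mapsto H(x(t),c,y)$, for $y\in\mathbb R$, are the required lifts. ∎

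*Proof of Theorem B(1) and (2).* Call $X\subseteq\mathbb R^n$ *$\mathcal F$-saturated* if membership in $X$ is constant along all $\mathcal F$-paths. The atoms of the Boolean algebra generated by $\mathcal F$ are locally closed, and each locally closed definable set is a difference of two closed definable sets. So $X\in\mathcal R^\sharp$ if and only if $X$ is $\mathcal F$-saturated for some $\mathcal F$.

This description shows that $\mathcal R^\sharp$ contains all closed definable sets. It also shows that $\mathcal R^\sharp$ is closed under Boolean operations, products, permutations of coordinates, and taking unions of path components. By Proposition 5.4, the projection of an $\mathcal F$-saturated set is $\mathcal Z$-saturated.

Finally, the boundary of an $\mathcal F$-saturated set lies in the nowhere dense set $\bigcup_{F\in\mathcal F}\operatorname{bd}F$. So $\mathcal R^\sharp$ is noiseless. ∎

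The following proposition contains Theorem B(3).

**Proposition 5.5.** *Let $X\in\mathcal R^\sharp$ be nonempty, and let $d=\dim X$.*

(a) *There is a relatively open $X'\subseteq X$ in $\mathcal R^\sharp$, with $\dim(X\setminus X')<d$, such that each point of $X'$ has an open neighbourhood in $X'$ homeomorphic to the product of $\mathbb R^d$ and a totally disconnected space.*

(b) *Some map in $\mathcal R^\sharp$ embeds a box of $\mathbb R^d$ in $X$, and $X$ has topological dimension $d$.*

(c) *Every map in $\mathcal R^\sharp$ from a box to a Euclidean space is continuous on a sub-box.*

*Proof.* Since $\mathcal R^\sharp$ is noiseless, it is type A. So Lemma 5.3 applies within $\mathcal R^\sharp$.

Let $Y$ be $\mathcal F$-saturated and thin over $\mathbb R^e$. Apply the lemma to $Z=\operatorname{cl}Y$, with the sets $Z\times\mathbb R$ and $(F\cap Z)\times\mathbb R$ for $F\in\mathcal F$. Each graph $\{(x,h_x(c)):x\in V\}$ that meets $Z$ lies in $Z$ and in a single atom of $\mathcal F$. Being path connected, it lies in $Y$ or misses $Y$. Thus a definable dense open subset of $\mathbb R^e$ is a union of boxes $V$ for which
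$$Y|_V=\{(x,h_x(c)):x\in V,\ c\in A\}\quad\text{for some }A\subseteq C^k.\tag{2}$$

For (a), apply (2) to $X$ and each coordinate projection $\pi$ to $\mathbb R^d$, obtaining dense open sets $U_\pi$. Put $X'=X\cap\bigcup_\pi\pi^{-1}(U_\pi)$.

For (b), note that $X'$ is nonempty, so $X$ contains one of the graphs in (2). This graph is a path component of $X|_V$, so it belongs to $\mathcal R^\sharp$. Hence the topological dimension of $X$ is at least $d$. For the reverse inequality, use Nöbeling's theorem (see [FHW, §2]): a closed set of topological dimension at least $m$ has a coordinate projection to $\mathbb R^m$ with interior. Apply it to $\operatorname{cl}X$, noting that $\dim\operatorname{cl}X=d$.

For (c), the graph of the map is thin over its domain space, by noiselessness. Apply (2). ∎

## 6. Proof of Theorem C

In this section "definable" means definable in $\mathcal R^\sharp$. As in Weil's group chunk argument and in [P], we spread generic continuity by translations.

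Let $G$ be a definable group of dimension $d$, and take $G'\subseteq G$ as in 5.5(a). Give $G'$ the *leaf topology*, whose basic open sets are the path components of its relatively open subsets. In this topology $G'$ is locally homeomorphic to $\mathbb R^d$. Every continuous map from a locally path connected space to $G'$ remains continuous for the leaf topology.

A *chart* is a definable injection from a box in $\mathbb R^d$ to $G$. Charts exist by 5.5(b).

**Lemma 6.1.** *Let $\alpha$ be a definable map from a box in some $\mathbb R^m$ to $G$, and let $\psi$ be a chart. There are sub-boxes $A,B$ of their domains such that $\mu(x,y)=\alpha(x)\psi(y)$ maps $A\times B$ continuously into $G'$ with the leaf topology. For each $a\in A$, the map $\mu(a,\cdot)$ is an open embedding of $B$.*

*Proof.* By 5.5(c), we may assume that $\mu$ is continuous. If $\mu^{-1}(G\setminus G')$ had interior, then fixing $x$ would give a continuous injection of a $d$-dimensional box into $G\setminus G'$. This is impossible, since $G\setminus G'$ has topological dimension less than $d$. So $\mu^{-1}(G\setminus G')$ is nowhere dense, and we can shrink the boxes to avoid it. The last assertion follows from invariance of domain. ∎

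**The topology.** Write $\mathcal N_a$ for the neighbourhood filter of a point $a$ of Euclidean space. Apply Lemma 6.1 to two charts $\varphi,\psi$. Then each $\mu(\cdot,b)$ is also an open embedding. For $(a,b)\in A\times B$, the leaf neighbourhoods of $\mu(a,b)$ therefore generate the filter $\varphi(\mathcal N_a)\psi(b)=\varphi(a)\psi(\mathcal N_b)$ on $G$. Hence
$$\varphi(a)^{-1}\varphi(\mathcal N_a)=\psi(\mathcal N_b)\psi(b)^{-1}.\tag{3}$$
Call this filter $\mathcal N$. By (3), it depends on neither $a\in A$ nor $b\in B$. By the continuity of $\mu$, every member of $\mathcal N$ contains a product of two members.

Let $\varphi'$ be any chart. Applying (3) to $\varphi'$ and $\psi|_B$ gives
$$\varphi'(a)^{-1}\varphi'(\mathcal N_a)=\mathcal N\quad\text{for all $a$ in some sub-box}.\tag{4}$$
Taking $\varphi'(x)=\varphi(x)g$, for $x\in A$, gives $g^{-1}\mathcal Ng=\mathcal N$ for every $g\in G$.

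It follows that the filters $g\mathcal N$ are the neighbourhood filters of a topology $\tau$ in which multiplication is continuous. By (3), $\varphi|_A$ and $\psi|_B$ are open embeddings for $\tau$, so $\tau$ is locally Euclidean. The continuous bijection $(g,h)\mapsto(g,gh)$ is open by invariance of domain, so inversion is continuous.

Thus $(G,\tau)$ is a locally Euclidean topological group. It is a Lie group by the theorem of Gleason and Montgomery–Zippin [MZ]. Uniqueness of the topology follows from (4).

**Homomorphisms.** Let $\alpha$ be a definable map from a box to $G$, and apply Lemma 6.1 to $\alpha$ and $\psi|_B$. The leaf neighbourhoods of $\mu(a,b)$ generate $\alpha(a)\psi(\mathcal N_b)$, which is its $\tau$-neighbourhood filter. So $\alpha$ is $\tau$-continuous on a sub-box.

Now let $f$ be a definable homomorphism into $G$. Apply the preceding remark to the composite of $f$ with a chart of its domain that is an open embedding. Then $f$ is continuous at one point, hence everywhere.

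**The identity component.** Let $W$ be the largest $\tau$-open set contained in $G'$ on which the identity map from $\tau$ to the Euclidean topology is continuous. Fix $a\in A$. Then $g\in W$ if and only if $x\mapsto g\varphi(a)^{-1}\varphi(x)$ maps a neighbourhood of $a$ continuously into $G'$. So $W$ is definable. It is $\tau$-dense by Lemma 6.1 with $m=0$.

By invariance of domain, $\tau$ and the leaf topology agree on $W$. So Euclidean paths in $W$ are $\tau$-continuous. Therefore, if $G^0$ is the identity component, $W\cap G^0$ is a union of Euclidean path components of $W$. It is definable by Theorem B(2). Since it is open and dense in $G^0$, the group
$$G^0=(W\cap G^0)(W\cap G^0)^{-1}$$
is definable. This proves Theorem C(1).

**Rings.** Let $F$ be as in Theorem C(2), and give $(F,+)$ its Lie topology. Left and right multiplications are definable endomorphisms, hence continuous. So the identity component $F^0\neq0$ is a two-sided ideal. Multiplication on either side by a nonzero element is injective. It therefore maps $F^0$ onto an open subgroup of $F^0$, that is, onto $F^0$.

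Choose $0\ne a\in F^0$. For any $b\in F$ we have $ab\in F^0=aF^0$, so $b\in F^0$. Thus $F$ is connected, and all multiplications by nonzero elements are bijective. Hence $F$ is a division ring.

A connected abelian Lie group is divisible, so $F$ has characteristic $0$. Then $(F,+)$ is torsion-free, and so is isomorphic to some $\mathbb R^d$. Multiplication is biadditive and separately continuous, hence $\mathbb R$-bilinear. Frobenius' theorem on finite-dimensional real division algebras completes the proof. ∎

## 7. Further consequences

The first consequence extends the main theorem of [HM] from projections of closed sets to arbitrary quantifier depth.

**Corollary 7.1.** *Suppose that $\mathcal R$ expands the real field and does not define $\mathbb Z$. Then every nonempty set definable in $\mathcal R^\circ$, or in $\mathcal R^\sharp$, is Lebesgue measurable, and its topological, Hausdorff and Assouad dimensions coincide.*

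*Proof.* In a noiseless expansion of the real field, $\dim$ equals Assouad dimension on all definable sets [HM, §1]. By Theorem B it also equals topological dimension, and Hausdorff dimension lies between the two. The boundary of a definable subset of $\mathbb R^n$ has dimension less than $n$, so it is null. ∎

Recall that a structure on $\mathbb R$ is *d-minimal* if every definable subset of $\mathbb R$ is the union of an open set and finitely many discrete sets, with a bound on their number that is uniform in definable families.

**Corollary 7.2.** *An expansion of the real field has d-minimal open core if and only if every closed nowhere dense definable subset of $\mathbb R$ is a finite union of discrete sets.*

*Proof.* The condition is clearly necessary. If it holds, the middle-thirds Cantor set is not definable, so neither is $\mathbb Z$. By Theorem A, every subset of $\mathbb R$ definable in the open core has nowhere dense boundary. It is therefore the union of an open set and finitely many discrete sets. Farris and Hieronymi [FaH] prove that, in expansions of the real field, this property implies the uniform bound. ∎

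Finally, Walsberg shows in [W, §2] that the main conjecture implies his Conjecture 2, so that conjecture holds too. It states that an expansion of $(\mathbb R,<,+)$ that defines no isomorphic copy of $(\mathcal P(\mathbb N),\mathbb N,\in,+1)$ has generically locally o-minimal open core.
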